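\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calG}{\mathcal G}
\newcommand{\calI}{\mathcal I}
\newcommand{\calF}{\mathcal F}
\newcommand{\calS}{\mathcal S}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
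\newcommand{\calC}{\mathcal C}
\newcommand{\bbf}{\mathbf f}
\newcommand{\M}{\mathrm M}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\RigDM}{\mathrm{RigDM}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Tate motives on local models and semistability at parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the motivic nearby cycles of every minuscule parahoric local model over a $p$-adic field are stratified Tate, and we determine which inertial types occur in them.
Using rigid analytic motives, we deduce that the $p$-adic \'etale cohomology of a proper scheme with these singularities is semistable over an explicit extension of the reflex field.
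This gives the $\ell=p$ case of the unipotence of inertia for Shimura varieties of parahoric level which are compact of abelian type, or of Hodge type with stabilizer level, for $p>2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mathrm{Sh}$ be a Shimura variety whose level at $p$ is parahoric, and let $E$ be a $p$-adic completion of its reflex field.
The Langlands correspondence makes a simple prediction about the representations
\[
H^n(\mathrm{Sh}_{\overline E},\Q_\ell)
\]
of $\Gal(\overline E/E)$.
If the underlying group is unramified at $p$, inertia should act unipotently for $\ell\ne p$, and the representation should be semistable for $\ell=p$.
For a ramified group, the same should hold over a splitting field.

For $\ell\neq p$ this can be checked on nearby cycles, and hence on a \emph{local model}, a degeneration of a flag variety having the same singularities as the integral model of $\mathrm{Sh}$.
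These nearby cycles are well understood through the work of Gaitsgory \cite{Gai}, Haines--Ng\^o \cite{HN}, Pappas--Zhu \cite{PZ} and Haines--Richarz \cite{HR}, and in full generality through \cite{AGLR,ALWY}.

For $\ell=p$, the usual geometric approach is to find a semistable model and to apply Tsuji's comparison theorem \cite{Tsu}.
However, local models are rarely semistable \cite{HPR}.
Semistable modifications have been constructed in particular cases, for example by Genestier \cite{Gen}, Faltings \cite{Fal} and G\"ortz \cite{Goe}.
Recently Yang--Zachos--Zhao \cite{YZZ} obtained potentially semistable models for a class of Shimura varieties of maximal parahoric level.
Ochiai's comparison of $\ell$-adic and $p$-adic traces \cite{Och} needs no such model, but it concerns the alternating sum over all degrees.
We are not aware of a published result for general groups and parahorics.

In this paper we prove such a result without modifying the model.
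The point is that the relevant property of the singularities holds already for motives, and is therefore inherited by Hyodo--Kato cohomology.

\subsection{Semistability}
Let $G$ be a connected reductive group over a finite extension $F/\Q_p$, let $\calG$ be a parahoric model, and let $\mu$ be a minuscule conjugacy class of geometric cocharacters, with reflex field $E$.
We make no assumption on $p$ or on the ramification of $G$.
Write $\calM$ for the associated local model, cf.~Theorem \ref{thm:localmodel}.
Let $\Lambda_\mu$ be the Weyl orbit of cocharacters determined by $\mu$.
It is a finite set with an action of $\Gal(\overline E/E)$, coming from the action on the based root datum.
Let $E_\mu/E$ be the extension cut out by this action.
It is contained in every extension of $E$ which splits $G$.

We say that an $\calO_E$-scheme is \emph{modelled on $\calM$} if its singularities along the special fiber are smoothly equivalent to singularities of $\calM$, cf.~Definition \ref{def:modelled}.
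A \emph{good compactification} is a compactification by a relative simple normal crossings divisor, cf.~Definition \ref{def:good}.
A proper scheme is its own good compactification.

\begin{theorem}\label{thm:A}
Let $X$ be an $\calO_E$-scheme which is modelled on $\calM$ and has a good compactification.
Let $V$ be $H^n(X_{\overline E},\Q_p)$ or $H^n_c(X_{\overline E},\Q_p)$, for some $n\geq 0$.
\begin{enumerate}
\item Every irreducible constituent of the action of inertia on $D_\pst(V)$ occurs in the permutation representation on $\Lambda_\mu$.
\item The representation $V$ is semistable over $E_\mu$.
In particular, it is semistable over $E$ if $G$ splits over an unramified extension.
\end{enumerate}
\end{theorem}

Both statements are optimal, as the example $X=\calM$ shows (Remark \ref{rem:sharp}).

\subsection{Nearby cycles on local models}
Let $K=\breve E$ be the completion of the maximal unramified extension of $E$.
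Its absolute Galois group $I$ is the inertia group of $E$.
We base change $\calM$ to $\calO_K$ and denote by $j$ and $i$ the inclusions of its generic and special fibers.
A rational representation $\rho$ of a finite quotient of $I$ defines an Artin motive over $K$, which we pull back to the generic fiber.

\begin{theorem}\label{thm:B}
Consider motives with rational coefficients.
\begin{enumerate}
\item The nearby cycles motive $\Psi_\calM$ restricts to a finite sum of Tate motives $\Q(a)[b]$ on each Iwahori orbit in the special fiber of $\calM$.
The same holds for $i^*j_*\rho$.
\item We have $i^*j_*\rho=0$ if and only if $\rho$ has no irreducible constituent in common with $\Q[\Lambda_\mu]$.
\end{enumerate}
\end{theorem}

Part (2) does not follow formally from its $\ell$-adic counterpart, since realization functors are not known to be conservative.
The proof uses that $i^*j_*$ commutes with hyperbolic localization \cite{Bra,Ric}, and that the hyperbolic localizations for all regular cocharacters together control an Iwahori-equivariant object.
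For \'etale sheaves, this technique is due to Ansch\"utz--Gleason--Louren\c co--Richarz \cite[\S6]{AGLR}.
Cass--van den Hove--Scholbach \cite[\S4.4]{CHS2} showed that it also detects Tate motives, and proved the analogue of (1) for Beilinson--Drinfeld Grassmannians of split groups over $\A^1$.
Our induction in Section \ref{sec:nearby} follows theirs.
In our situation the fixed point scheme is ramified over the base, and this is what produces the set $\Lambda_\mu$ in (2).

\subsection{Rigid analytic motives}
We pass from Theorem \ref{thm:B} to Theorem \ref{thm:A} using the rigid analytic motives of Ayoub \cite{Ayo15} and Ayoub--Gallauer--Vezzani \cite{AGV}.
A compact rigid analytic motive has \emph{good reduction} if it lies in the thick subcategory generated by Tate twists of motives of generic fibers of quasi-compact smooth formal schemes.
This subcategory is closed under extensions, so the notion corresponds to semistable Galois representations, rather than crystalline ones.

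\begin{theorem}\label{thm:C}
If $X$ is proper and modelled on $\calM$, then the rigid analytic motive of its generic fiber has good reduction over $\breve E_\mu$.
\end{theorem}

A more precise statement is Proposition \ref{prop:proper}.
Applying the Hyodo--Kato realization of \cite{BKV,BGV} to it gives Theorem \ref{thm:A}.

\subsection{Shimura varieties}
The integral models of Kisin--Pappas--Zhou \cite{KP,KPZ} are modelled on local models, which leads to the following consequence.

\begin{corollary}\label{cor:Shimura}
Let $(\mathsf G,\mathsf X)$ be a Shimura datum, let $p>2$, and let $\mathsf K=\mathsf K_p\mathsf K^p$ with $\mathsf K_p$ parahoric and $\mathsf K^p$ sufficiently small.
Assume one of the following.
\begin{enumerate}
\item The datum is of abelian type and $\mathrm{Sh}_{\mathsf K}$ is proper.
\item The datum is of Hodge type and $\mathsf K_p$ is the full stabilizer of a point in the extended building.
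\end{enumerate}
Let $E$ be a completion of the reflex field at a place above $p$.
Then the conclusions of Theorem \ref{thm:A} hold for $H^n(\mathrm{Sh}_{\mathsf K,\overline E},\Q_p)$ and $H^n_c(\mathrm{Sh}_{\mathsf K,\overline E},\Q_p)$.
\end{corollary}

For example, the cohomology of the Siegel modular variety of any genus with Iwahori level at an odd prime $p$ is semistable over $\Q_p$.
We make no claim about the rank of the monodromy operator, and in particular none about the weight-monodromy conjecture.

\section{Preliminaries}

\begin{notation}
Throughout, $K=\breve E$, with ring of integers $\calO$, residue field $k=\overline{\mathbf F}_p$ and absolute Galois group $I$.
We put $K_0=W(k)[1/p]$.
Schemes over $\calO$ are separated and of finite type.
For such a scheme $f\colon X\to\Spec\calO$ we write
\[
X_\eta\xrightarrow{\ j\ }X\xleftarrow{\ i\ }X_s
\]
for the generic and special fibers.
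A subcategory is \emph{thick} if it is closed under shifts, cones and direct summands.
\end{notation}

\subsection{Motives}
We write $\DM(X)$ for the category of \'etale motives with rational coefficients, or equivalently of Beilinson motives \cite{Ayo14,CD}.
We use its six functors, together with smooth and proper base change, localization, homotopy invariance and absolute purity.
By \'etale descent, pullback along a smooth surjection is conservative.
In characteristic $p$, pullback to the perfection is an equivalence, and the six functors extend to perfections of finite type $k$-schemes \cite{EK,RS}.
The compact objects of $\DM(k)$ are dualizable.

For $g\colon Z\to\Spec k$ we put $\Gamma_c(Z,\calF)=g_!\calF$, and $\Gamma_c(Z)=\Gamma_c(Z,\Q)$.
An object of $\DM(k)$ is \emph{Tate} if it is a finite sum of objects $\Q(a)[b]$.
The higher $K$-groups of $k$ are torsion, so $\Hom(\Q,\Q(a)[b])$ is $\Q$ for $a=b=0$ and vanishes otherwise.
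Hence Tate objects form a thick subcategory.
We call $Z$ \emph{Tate} if $\Gamma_c(Z)$ is.
By localization, if two among a scheme, a closed subscheme and its complement are Tate, then so is the third.

An \emph{Artin motive} over $K$ is a finite-dimensional rational representation of a finite quotient of $I$, regarded as an object of $\DM(K)$.
Such representations are semisimple and self-dual.
For a finite \'etale $K$-scheme $Z$, the pushforward of $\Q$ to $\Spec K$ is the permutation representation $\Q[Z]$ on $Z(\overline K)$.

\subsection{Specialization}
For $A\in\DM(K)$ and an $\calO$-scheme $X$, let
\[
\chi_X(A)=i^*j_*f_\eta^*A\in\DM(X_s).
\]
If $X=\Spec\calO$ we omit the subscript.
These functors preserve colimits and commute with Tate twists.
Smooth base change gives
\begin{equation}\label{eq:smooth}
g_s^*\chi_X(A)\cong\chi_Y(A)\qquad\text{for } g\colon Y\to X\text{ smooth}.
\end{equation}
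Proper base change and the projection formula give
\begin{equation}\label{eq:proper}
f_{s*}\chi_X(A)\cong\chi(f_{\eta*}\Q\otimes A)\qquad\text{for } X\text{ proper}.
\end{equation}

\begin{lemma}\label{lem:Artin}
For an Artin motive $\rho$, we have $\chi(\rho)\cong\rho^I\otimes(\Q\oplus\Q(-1)[-1])$.
\end{lemma}

\begin{proof}
For the trivial representation this is absolute purity.
Let $L/K$ be a finite Galois extension with group $\Gamma$, and write $\Q[\Gamma]=\Q\oplus\rho_0$.
The residue field of $L$ is again $k$.
Therefore \eqref{eq:proper} and absolute purity for $\calO_L$ give
\[
\chi(\Q)\oplus\chi(\rho_0)\cong\chi(\Q[\Gamma])\cong\Q\oplus\Q(-1)[-1]\cong\chi(\Q).
\]
The endomorphism algebra of the right side is finite-dimensional.
Comparing dimensions, we find that $\chi(\rho_0)$ has no nonzero endomorphism, so it vanishes.
Every nontrivial irreducible Artin motive is a summand of some $\rho_0$.
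\end{proof}

Fix a uniformizer of $K$.
Let $\mathscr U\in\DM(K)$ be the colimit of the symmetric powers of the corresponding Kummer extension of $\Q(-1)$ by $\Q$.
Then $\chi_X(\mathscr U)$ is Ayoub's motive of unipotent nearby cycles, and $\chi(\mathscr U)\cong\Q$, cf.~\cite[\S\S10--11]{Ayo14}.

\begin{definition}
Let $\mathscr A=\colim_L\mathscr U\otimes\Q[\Gal(L/K)]$, where $L$ runs over the finite Galois extensions of $K$ in $\overline K$.
The \emph{nearby cycles motive} of $X$ is $\Psi_X=\chi_X(\mathscr A)$.
\end{definition}

\begin{lemma}\label{lem:point}
For an Artin motive $\rho$ of dimension $r$, we have $\chi(\mathscr A\otimes\rho)\cong\Q^{r}$.
\end{lemma}

\begin{proof}
If $\sigma$ is an Artin motive without invariants, then $\mathscr U\otimes\sigma$ is a colimit of iterated extensions of Tate twists of $\sigma$.
By Lemma \ref{lem:Artin} it is killed by $\chi$.
Thus for any Artin motive $\sigma$, the inclusion of the invariants induces $\sigma^I\otimes\Q\cong\chi(\mathscr U\otimes\sigma)$.
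Take $\sigma=\Q[\Gal(L/K)]\otimes\rho$.
For large $L$ its invariants have dimension $r$, and the transition maps are injective.
\end{proof}

\subsection{Hyperbolic localization}
Suppose that $\Gm$ acts on an $\calO$-scheme $X$, and that $X$ is covered by stable affine opens.
The fixed points, attractor and repeller form a diagram
\[
X^0\xleftarrow{\ q^\pm\ }X^\pm\xrightarrow{\ p^\pm\ }X,
\]
whose formation commutes with base change \cite{Ric}.
Put $L=q^+_!p^{+*}$, and define $L_\eta$ and $L_s$ similarly on the fibers.
Braden's theorem states that the natural map $q^-_*p^{-!}\to L$ is an isomorphism on $\Gm$-equivariant objects.
For motives, this is \cite[Proposition 2.5]{CHS1}.
We recall a standard consequence, cf.~\cite{Ric} and \cite[\S4.4]{CHS2}.

\begin{lemma}\label{lem:commute}
For $A\in\DM(K)$ there is an isomorphism $L_s\chi_X(A)\cong i^{0*}j^0_*L_\eta(f_\eta^*A)$, where $i^0$ and $j^0$ are the inclusions of the fibers of $X^0$.
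\end{lemma}

\begin{proof}
The motive $\calF=f_\eta^*A$ is equivariant.
So is $j_*\calF$, by smooth base change.
Alternating between base change and Braden's theorem, we obtain
\[
L_si^*j_*\calF\cong i^{0*}Lj_*\calF\cong i^{0*}q^-_*p^{-!}j_*\calF\cong i^{0*}j^0_*q^-_{\eta*}p^{-!}_\eta\calF\cong i^{0*}j^0_*L_\eta\calF.\qedhere
\]
\end{proof}

\subsection{Rigid analytic motives}
Let $\RigDM(K)$ be the category of rigid analytic \'etale motives over $K$ with rational coefficients.
Analytification $A\mapsto A^\an$ is a symmetric monoidal functor $\DM(K)\to\RigDM(K)$ which preserves compact objects.
It sends the homological motive $\M(Y)$ of a smooth variety to $\M(Y^\an)$.
We use the same symbol for an Artin motive and its analytification.

There is also a symmetric monoidal functor $\xi\colon\DM(k)\to\RigDM(K)$.
For a smooth formal $\calO$-scheme, it sends the motive of the special fiber to the motive of the generic fiber.
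It preserves compact objects, and it is compatible with base change to finite extensions of $K$.
We need the following two results.

\begin{theorem}[{Ayoub, Ayoub--Gallauer--Vezzani; \cite[\S2.5]{Ayo15}, \cite[\S\S3.7--3.8]{AGV}}]\label{thm:AGV}\leavevmode
\begin{enumerate}
\item For $B\in\DM(k)$ and $A\in\DM(K)$, there is a natural isomorphism $\Hom(\xi B,A^\an)\cong\Hom(B,\chi(A))$.
\item For each compact $N\in\RigDM(K)$, there is a finite Galois extension $L/K$ such that $N_L$ lies in the thick subcategory generated by the objects $(\xi B)_L$, with $B$ compact.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Hyodo--Kato realization; \cite{BKV,BGV}}]\label{thm:HK}
The overconvergent Hyodo--Kato cohomology of \cite{CN} extends to a contravariant cohomological functor $H^*_\HK$ from compact objects of $\RigDM(K)$ to smooth representations of $I$ over $K_0$.
It has the following properties.
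\begin{enumerate}
\item For $Y$ smooth and proper over $K$, there is an $I$-equivariant isomorphism
\[
H^n_\HK(\M(Y^\an))\cong D_\pst(H^n(Y_{\overline K},\Q_p)).
\]
\item For $Y$ smooth over $k$, $Z$ finite \'etale over $K$ and $m\in\Z$, we have
\[
H^n_\HK(\xi\M(Y)(m)\otimes\Q[Z])\cong H^n_\rig(Y/K_0)\otimes_\Q\Q[Z],
\]
where $I$ acts only on the second factor.
\end{enumerate}
\end{theorem}

Part (1) incorporates the potentially semistable comparison theorem \cite{Tsu,Bei}.
We will not use the Frobenius or the monodromy operator.

\section{Geometry of local models}

\subsection{Affine flag varieties}
The group $G$ is quasi-split over $\breve F$.
Choose a maximal $\breve F$-split torus $S$ whose apartment contains the facet $\bbf$ of $\calG$.
Its centralizer $T$ is a maximal torus which lies in a Borel subgroup over $\breve F$.
So we can identify $\Lambda_\mu$, as an $I$-set, with the set of geometric cocharacters of $T$ in the class $\mu$.

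Choose an alcove in this apartment whose closure contains $\bbf$.
Let $\calI\to\calG$ be the corresponding Iwahori group scheme over $\calO_{\breve F}$.
The torus $S$ extends to a split subtorus of $\calI$.
Let $W$ be the Iwahori--Weyl group, and $W_\bbf$ the finite subgroup attached to $\bbf$.

The Witt vector affine flag variety $\Fl_\bbf=LG/L^+\calG$ is an increasing union of perfections of projective $k$-schemes \cite{Zhu,BS}.
Its $L^+\calI$-orbits $O_w$ are indexed by their base points $w\in W/W_\bbf$.
Each $O_w$ is a perfect affine space parametrized by a product of affine root groups.
In particular, the orbit map $L^+\calI\to O_w$ has a section.
We write $\Fl$ for the flag variety of $\calI$.

\subsection{Multiplicative group actions}
A cocharacter $\lambda\in X_*(S)$ is \emph{regular} if its centralizer is $T$.
It acts on $\Fl_\bbf$ through Teichm\"uller lifts.
Let $U$ be the unipotent subgroup of $G_{\breve F}$ which it contracts.

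\begin{proposition}[{\cite[Theorem 5.2, Lemma 5.3]{AGLR}}]\label{prop:AGLR}\leavevmode
\begin{enumerate}
\item For regular $\lambda$, the fixed points in $\Fl_\bbf$ are the points $w\in W/W_\bbf$.
The attractor $\calS_w$ of $w$ is locally closed, with $\calS_w(k)=U(\breve F)w$, and these attractors stratify $\Fl_\bbf$.
\item For each $w$, there is a regular $\lambda$ for which $\calS_w\cap O_w=\{w\}$.
\end{enumerate}
\end{proposition}

For split groups in equal characteristic, the next lemma is contained in \cite[\S4.4]{CHS2}.

\begin{lemma}\label{lem:intersection}
For regular $\lambda$ and $v,w\in W/W_\bbf$, the intersection $O_v\cap\calS_w$ is Tate.
\end{lemma}

\begin{proof}
Let $\tilde v\in W$ be the shortest representative of $v$.
Then $O_{\tilde v}\to O_v$ is an isomorphism.
The preimage of $\calS_w$ in $\Fl$ is stratified by the $\calS_{\tilde w}$ with $\tilde w\in wW_\bbf$.
We may therefore work in $\Fl$.

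We use induction on the length of $v$.
In length zero, $O_v$ is a point.
Otherwise write $v=us$, with $s$ a simple reflection and $u<v$.
Let $\pi$ be the projection from $\Fl$ to the partial flag variety of $s$.
Its fibers are perfect projective lines.
It maps $O_u$ isomorphically onto $\pi(O_u)$, and $\pi^{-1}\pi(O_u)$ is the union of the closed part $O_u$ and the open part $O_v\cong O_u\times\A^{1,\perf}$.

The fixed points in the fiber over $\pi(w)$ are $w$ and $ws$.
Label them $w'$ and $w''$, in such a way that the complement of $w'$ in this fiber is attracted to $w''$.
The group $U(\breve F)$ acts transitively on the $k$-points of $\calS_{\pi(w)}$.
Hence every fiber over such a point meets $\calS_{w'}$ in exactly one point, and the rest of the fiber lies in $\calS_{w''}$.

Put $C=\pi(O_u)\cap\calS_{\pi(w)}$ and $P=\pi^{-1}(C)$.
The subset $P\cap\calS_{w''}$ is locally closed and dense in $P$, so it is open.
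Its complement $P\cap\calS_{w'}$ is proper over $C$ and maps bijectively to $C$ on $k$-points.
This map is thus a universal homeomorphism of perfect schemes, i.e., an isomorphism.

Now $C\cong P\cap O_u$ is the union of the closed part $O_u\cap\calS_{w'}$ and the open part $O_u\cap\calS_{w''}$.
So $C$ is Tate by induction.
Consequently $P\cap\calS_{w'}\cong C$ and $P\cap O_v\cong C\times\A^{1,\perf}$ are Tate.
Removing the closed subscheme $O_u\cap\calS_{w'}$ from the first shows that $O_v\cap\calS_{w'}$ is Tate.
Removing the latter from the second shows that $O_v\cap\calS_{w''}$ is Tate.
\end{proof}

\subsection{Local models}
We only use the following properties of the local model.

\begin{theorem}[{\cite{AGLR,GL}}]\label{thm:localmodel}
The local model $\calM$ is a normal, flat, projective $\calO_E$-scheme with reduced special fiber and with an action of $\calG_{\calO_E}$.
Its generic fiber is the variety of parabolic subgroups of $G$ of type $\mu$.
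The perfection of its geometric special fiber is isomorphic to a closed union of finitely many orbits $O_w\subset\Fl_\bbf$.
This isomorphism is equivariant along $L^+\calG\to\calG_k^\perf$.
\end{theorem}

From now on we base change $\calM$ to $\calO$, and we identify $\calM_s^\perf$ with its image in $\Fl_\bbf$.
A regular $\lambda\in X_*(S)$ defines a $\Gm$-action on $\calM$, which induces the above action on $\calM_s^\perf$.
By Sumihiro's theorem \cite[Corollary 3.11]{Sum}, $\calM$ is covered by stable affine opens.

\begin{lemma}\label{lem:fixed}
The fixed point scheme $\calM^0$ is finite over $\calO$.
Its generic fiber $\Phi$ is \'etale over $K$ and independent of $\lambda$, and $\Phi(\overline K)\cong\Lambda_\mu$ as $I$-sets.
\end{lemma}

\begin{proof}
The fixed locus of $\Gm$ on the smooth variety $\calM_\eta$ is smooth.
A parabolic subgroup normalized by $\lambda$ contains $\lambda$, and hence a maximal torus containing $\lambda$.
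By regularity, this torus is $T$.
The parabolic subgroups of type $\mu$ containing $T$ correspond bijectively and $I$-equivariantly to the cocharacters in $\Lambda_\mu$ which define them.
This proves the claims about $\Phi$.
The special fiber of $\calM^0$ is finite by Proposition \ref{prop:AGLR}.
So $\calM^0$ is proper and quasi-finite.
\end{proof}

As $\calO$ is henselian, $\calM^0$ is a disjoint union of local schemes $\calM^0_w$, indexed by the fixed points $w\in\calM_s$.
Let $\Phi_w\subset\Phi$ be the generic fiber of $\calM^0_w$.
It may be empty.

\section{Nearby cycles}\label{sec:nearby}

\subsection{Constant terms}
For $A\in\DM(K)$, let $\calT_A\subset\DM(k)$ be the thick subcategory generated by the Tate twists of $\chi(A\otimes\Q[\Lambda_\mu])$.
It is stable under tensoring with Tate objects.

\begin{lemma}\label{lem:CT}
Let $\lambda$ be regular and let $w\in\calM_s$ be a fixed point.
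There are integers $d_x\geq0$, indexed by the closed points $x\in\Phi_w$, such that
\[
\Gamma_c(\calS_w\cap\calM_s,\chi_\calM(A))\cong\bigoplus_{x\in\Phi_w}\chi(A\otimes\Q[x])(-d_x)[-2d_x].
\]
In particular, this motive lies in $\calT_A$.
\end{lemma}

\begin{proof}
The attractor of $x$ in the smooth variety $\calM_\eta$ is an affine space over $x$, of some dimension $d_x$.
By homotopy invariance and the projection formula, $L_\eta(f_\eta^*A)$ restricts to $A|_x(-d_x)[-2d_x]$ on $x$.
Now restrict the isomorphism of Lemma \ref{lem:commute} to the component $\calM^0_w$, and push it forward to $\Spec k$.
The left side becomes $\Gamma_c(\calS_w\cap\calM_s,\chi_\calM(A))$.
Since $\calM^0_w$ is finite over $\calO$, proper base change identifies the right side with the displayed sum.
Finally, each $\Q[x]$ is a summand of $\Q[\Phi]\cong\Q[\Lambda_\mu]$.
\end{proof}

\subsection{Stalks}

\begin{proposition}\label{prop:stalks}
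For any $A\in\DM(K)$, the restriction of $\chi_\calM(A)$ to each orbit $O_w\subset\calM_s$ is the pullback of an object of $\calT_A$.
\end{proposition}

\begin{proof}
Put $\calF=\chi_\calM(A)$, and let $\calF_w\in\DM(k)$ be its $*$-restriction to the point $w$.
The action and the projection $a,\mathrm{pr}\colon\calI_\calO\times_\calO\calM\to\calM$ are both smooth.
So $a_s^*\calF\cong\mathrm{pr}_s^*\calF$ by \eqref{eq:smooth}.
Choose a section $\sigma\colon O_w\to\calI_k^\perf$ of the orbit map.
Pulling back along $x\mapsto(\sigma(x),w)$ shows that $\calF|_{O_w}$ is the pullback of $\calF_w$.

It remains to see that $\calF_w\in\calT_A$.
Enumerate the fixed points of $\calM_s$ as $w_1,\dots,w_m$, such that $Z_r=\bigcup_{t\geq r}O_{w_t}$ is closed for every $r$.
We use induction on $r$.
Let $w=w_r$, and choose a regular $\lambda$ with $\calS_w\cap O_w=\{w\}$ by Proposition \ref{prop:AGLR}(2).
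The subset $Z_{r+1}$ is closed and $\Gm$-stable and does not contain $w$, so it does not meet $\calS_w$.
Thus $\calS_w\cap Z_r=\{w\}$.
The complement $Y$ of $w$ in $\calS_w\cap\calM_s$ is therefore stratified by the $\calS_w\cap O_{w_t}$ with $t<r$.

By the first paragraph and the projection formula,
\[
\Gamma_c(\calS_w\cap O_{w_t},\calF)\cong\Gamma_c(\calS_w\cap O_{w_t})\otimes\calF_{w_t}.
\]
For $t<r$ this lies in $\calT_A$, by Lemma \ref{lem:intersection} and induction.
Hence so does $\Gamma_c(Y,\calF)$.
In the localization triangle
\[
\Gamma_c(Y,\calF)\to\Gamma_c(\calS_w\cap\calM_s,\calF)\to\calF_w,
\]
the middle term lies in $\calT_A$ by Lemma \ref{lem:CT}.
We conclude that $\calF_w\in\calT_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $A=\rho$ or $A=\mathscr A$, the category $\calT_A$ consists of Tate objects, by Lemmas \ref{lem:Artin} and \ref{lem:point}.
So (1) follows from Proposition \ref{prop:stalks}.

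As $\rho$ is self-dual, it shares no constituent with $\Q[\Lambda_\mu]$ exactly when $(\rho\otimes\Q[\Lambda_\mu])^I=0$.
By Lemma \ref{lem:Artin}, this is equivalent to $\calT_\rho=0$.
In that case $\chi_\calM(\rho)$ vanishes on every stratum, and hence vanishes.
Conversely, if $\chi_\calM(\rho)=0$, then Lemma \ref{lem:CT} gives $\chi(\rho\otimes\Q[x])=0$ for all $x\in\Phi$, so that $\calT_\rho=0$.
\end{proof}

\subsection{Schemes modelled on a local model}

\begin{definition}\label{def:modelled}
Let $X$ and $X'$ be $\calO$-schemes with points $x\in X(k)$ and $x'\in X'(k)$.
We call $(X,x)$ and $(X',x')$ \emph{smoothly equivalent} if there are smooth $\calO$-morphisms $X\leftarrow Y\to X'$ and a point of $Y(k)$ mapping to $x$ and $x'$.
We say that $X$ is \emph{modelled on $\calM$} if each of its $k$-points is smoothly equivalent to a $k$-point of $\calM$.
For an $\calO_E$-scheme, this refers to its base change to $\calO$.
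\end{definition}

Taking fiber products shows that smooth equivalence is transitive.
If $X$ is proper and modelled on $\calM$, then $X_\eta$ is smooth.
Indeed, the images of the schemes $Y$ form an open neighborhood of $X_s$, which is all of $X$ by properness.

\begin{corollary}\label{cor:vanishing}
Let $X$ be proper and modelled on $\calM$.
If an irreducible Artin motive $\rho$ does not occur in $\Q[\Lambda_\mu]$, then $\chi(\M(X_\eta)\otimes\rho)=0$.
\end{corollary}

\begin{proof}
We have $\chi_\calM(\rho)=0$ by Theorem \ref{thm:B}.
By \eqref{eq:smooth}, the motive $\chi_X(\rho)$ vanishes on a smooth cover of $X_s$, so it is zero.
Then \eqref{eq:proper} gives $\chi(f_{\eta*}\Q\otimes\rho)=0$.
By Poincar\'e duality, the motive of each connected component of $X_\eta$ is a summand of a twist and shift of $f_{\eta*}\Q$.
\end{proof}

\section{Semistability}

\subsection{A criterion for good reduction}
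For a set $\Sigma$ of isomorphism classes of irreducible Artin motives, let $\calC_\Sigma\subset\RigDM(K)$ be the thick subcategory generated by the objects $\xi B\otimes\rho$, with $B\in\DM(k)$ compact and $\rho\in\Sigma$.

\begin{lemma}\label{lem:criterion}
Let $A\in\DM(K)$ be compact.
If $\chi(A\otimes\rho)=0$ for all irreducible $\rho\notin\Sigma$, then $A^\an\in\calC_\Sigma$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the complement of $\Sigma$.
Let $B$ and $B'$ be compact, and let $\rho$ and $\rho'$ be irreducible and non-isomorphic.
Theorem \ref{thm:AGV}(1) and Lemma \ref{lem:Artin} give
\[
\Hom(\xi B'\otimes\rho',\xi B\otimes\rho)\cong\Hom(B'\otimes B^\vee,\chi(\rho'^\vee\otimes\rho))=0.
\]
So there are no nonzero maps between $\calC_\Sigma$ and $\calC_{\Sigma'}$ in either direction.
It follows that the direct sums $N\oplus N'$, with $N\in\calC_\Sigma$ and $N'\in\calC_{\Sigma'}$, form a thick subcategory.

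Choose $L/K$ for $A^\an$ as in Theorem \ref{thm:AGV}(2), and let $\Gamma$ be its Galois group.
Push forward from $L$ to $K$ and use the projection formula.
This shows that $A^\an\otimes\Q[\Gamma]$ lies in the thick subcategory generated by the $\xi B\otimes\Q[\Gamma]$.
So does its summand $A^\an$.
Hence $A^\an\cong N\oplus N'$ as above.

For $\rho\in\Sigma'$, we have $\rho^\vee\cong\rho$, so the hypothesis gives
\[
\Hom(\xi B\otimes\rho,A^\an)\cong\Hom(B,\chi(\rho^\vee\otimes A))=0
\]
for all compact $B$.
Thus every map from an object of $\calC_{\Sigma'}$ to $A^\an$ is zero.
Applying this to the inclusion of $N'$, we find $N'=0$.
\end{proof}

\subsection{The proper case}
Let $\Sigma_\mu$ be the set of irreducible constituents of $\Q[\Lambda_\mu]$.
We say that a smooth representation of $I$ over $K_0$ is \emph{of type $\mu$} if all its irreducible constituents occur in $K_0[\Lambda_\mu]$.
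This class is closed under subquotients, extensions and duals.
The condition is unchanged if constituents are taken over $\overline{K_0}$.

\begin{proposition}\label{prop:proper}
Let $X$ be a proper $\calO$-scheme modelled on $\calM$.
Then $\M(X_\eta^\an)\in\calC_{\Sigma_\mu}$, and $D_\pst(H^n(X_{\overline K},\Q_p))$ is of type $\mu$ for all $n$.
\end{proposition}

\begin{proof}
The first claim combines Corollary \ref{cor:vanishing} and Lemma \ref{lem:criterion}.

The compact rigid analytic motives $N$ for which all $H^n_\HK(N)$ are of type $\mu$ form a thick subcategory.
By Theorem \ref{thm:HK}(2), it contains $\xi\M(Y)(m)\otimes\Q[\Lambda_\mu]$ for every smooth $k$-scheme $Y$ and every $m$.
The $\M(Y)(m)$ generate the compact objects of $\DM(k)$ as a thick subcategory, and each $\rho\in\Sigma_\mu$ is a summand of $\Q[\Lambda_\mu]$.
So this subcategory contains $\calC_{\Sigma_\mu}$.
The second claim now follows from Theorem \ref{thm:HK}(1).
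\end{proof}

Every $\rho\in\Sigma_\mu$ becomes trivial over $\breve E_\mu$, so this also proves Theorem \ref{thm:C}.

\subsection{Good compactifications}

\begin{definition}\label{def:good}
A \emph{good compactification} of an $\calO$-scheme $X$ consists of a proper $\calO$-scheme $\overline X$ and closed subschemes $D_1,\dots,D_r$ with $X=\overline X\setminus\bigcup_aD_a$, subject to the following condition.
Let $x\in\overline X(k)$ and $J=\{a\mid x\in D_a\}$.
Then there are an \'etale neighborhood $Y$ of $x$, an $\calO$-scheme $C$, and an \'etale morphism $Y\to\A^J_\calO\times_\calO C$, such that the preimage of $D_a$ in $Y$ is cut out by the $a$-th coordinate if $a\in J$, and is empty otherwise.
For an $\calO_E$-scheme, this notion refers to its base change to $\calO$.
\end{definition}

Nothing is assumed about the singularities of $C$.
For $J\subset\{1,\dots,r\}$ we put $D_J=\bigcap_{a\in J}D_a$, with $D_\emptyset=\overline X$.

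\begin{lemma}\label{lem:boundary}
If $X$ is modelled on $\calM$, then so is every $D_J$.
\end{lemma}

\begin{proof}
Let $x\in D_J(k)$.
Choose a chart $Y\to\A^{J'}_\calO\times_\calO C$ at $x$ as in Definition \ref{def:good}, where $J\subset J'$.
Let $c\in C(k)$ be the image of a point of $Y(k)$ above $x$.
Then $(D_J,x)$ is smoothly equivalent to $(C,c)$.

The image of $Y$ meets $\A^{J'}_k\times\{c\}$ in a nonempty open subset.
Hence there is a point of $Y(k)$ above $c$ at which all coordinates are nonzero.
Its image $x'$ in $\overline X$ lies in $X$, and $(C,c)$ is smoothly equivalent to $(X,x')$.
We conclude by transitivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The $p$-adic cohomology of any variety over a $p$-adic field is potentially semistable, with or without compact supports \cite{Bei}.
The action of inertia on $D_\pst$, and hence semistability, only depends on the restriction of a representation to inertia \cite[\S5]{Fon}.
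So we may base change to $\calO$.

Choose a good compactification of $X$.
By Lemma \ref{lem:boundary}, Proposition \ref{prop:proper} applies to every $D_J$.
There is an $I$-equivariant spectral sequence
\[
E_1^{a,b}=\bigoplus_{|J|=a}H^b(D_{J,\overline K},\Q_p)\Longrightarrow H^{a+b}_c(X_{\overline K},\Q_p).
\]
Potentially semistable representations are closed under subquotients, and $D_\pst$ is exact on them.
It follows that $D_\pst(H^n_c(X_{\overline K},\Q_p))$ is of type $\mu$.
The scheme $X_\eta$ is open in the smooth scheme $\overline X_\eta$, so Poincar\'e duality gives the same for $H^n(X_{\overline K},\Q_p)$.
This proves (1).

Inertia acts on $D_\pst(V)$ through a finite quotient, and hence semisimply.
By (1), the inertia group of $E_\mu$ therefore acts trivially.
This is equivalent to the semistability of $V$ over $E_\mu$.
If $G$ splits over an unramified extension, then $E_\mu/E$ is unramified, which gives the last claim.
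\end{proof}

\begin{remark}\label{rem:sharp}
Take $X=\calM$.
The cell decomposition of $\calM_\eta$ used in Lemma \ref{lem:CT} gives an isomorphism
\[
\bigoplus_nH^{2n}(\calM_{\overline K},\Q_p)(n)\cong\Q_p[\Lambda_\mu]
\]
of representations of $I$.
So every inertial type allowed by Theorem \ref{thm:A} does occur.
\end{remark}

\begin{example}
Let $F'/\Q_p$ be any finite extension and $H$ a split group over $F'$.
Let $G=\Res_{F'/\Q_p}H$, and suppose that $\mu$ is nontrivial at exactly one embedding $\tau$ of $F'$.
Then $E=\tau(F')$, and $\Gal(\overline E/E)$ acts trivially on $\Lambda_\mu$.
So Theorem \ref{thm:A} gives semistability over $E$ itself, although $G$ only splits over the Galois closure of $F'$, which may be wildly ramified over $E$.
\end{example}

\subsection{Application to Shimura varieties}

\begin{proof}[Proof of Corollary \ref{cor:Shimura}]
Let $\mathscr S/\calO_E$ be the integral model of \cite{KP,KPZ}.
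By the main theorem of \cite{KPZ}, it is \'etale locally isomorphic to the local model attached to $\mathsf G_{\Q_p}$, $\mathsf K_p$ and the Hodge cocharacter.
By Theorem \ref{thm:A}, it remains to find a good compactification.

In case (1), $\mathscr S$ is proper.
For data of Hodge type, this is Madapusi Pera's properness criterion \cite[\S4.1]{MP}.
In general, the geometric components of $\mathscr S$ are constructed as finite quotients of components of a model of Hodge type with the same adjoint group.

In case (2), we use the toroidal compactification of \cite[\S4.1]{MP}, for a smooth cone decomposition without self-intersections.
By \cite[Corollary 2.4]{LS}, it is \'etale locally the product of an affine torus embedding with another scheme, compatibly with the boundary strata.
The cones are smooth, so each such torus embedding has the form $\Gm^a\times\Gm^b\subset\A^a\times\Gm^b$.
These are charts as in Definition \ref{def:good}.
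\end{proof}

\begin{remark}
A scheme which is smooth over a scheme modelled on $\calM$ is again modelled on $\calM$.
For a proper Shimura variety of Hodge type as in Corollary \ref{cor:Shimura}, Theorem \ref{thm:A} therefore applies to the fiber powers of the universal abelian scheme $h$.
By the degeneration of the Leray spectral sequence, its conclusions also hold for cohomology with coefficients in any summand of a tensor power of $R^1h_*\Q_p$.
\end{remark}

\begin{thebibliography}{ALWY}

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c co, T.~Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[ALWY]{ALWY} J.~Ansch\"utz, J.~Louren\c co, Z.~Wu, J.~Yu, \emph{Gaitsgory's central functor and the Arkhipov--Bezrukavnikov equivalence in mixed characteristic}, arXiv:2311.04043.

\bibitem[Ayo14]{Ayo14} J.~Ayoub, \emph{La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

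\bibitem[Ayo15]{Ayo15} J.~Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).

\bibitem[AGV]{AGV} J.~Ayoub, M.~Gallauer, A.~Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).

\bibitem[Bei]{Bei} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[BGV]{BGV} F.~Binda, M.~Gallauer, A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem[BKV]{BKV} F.~Binda, H.~Kato, A.~Vezzani, \emph{On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.

\bibitem[Bra]{Bra} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

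\bibitem[CHS1]{CHS1} R.~Cass, T.~van den Hove, J.~Scholbach, \emph{The geometric Satake equivalence for integral motives}, arXiv:2211.04832.

\bibitem[CHS2]{CHS2} R.~Cass, T.~van den Hove, J.~Scholbach, \emph{Central motives on parahoric flag varieties}, arXiv preprint (2024).

\bibitem[CD]{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer Monographs in Mathematics (2019).

\bibitem[CN]{CN} P.~Colmez, W.~Nizio\l, \emph{On the cohomology of $p$-adic analytic spaces, I: The basic comparison theorem}, J. Algebraic Geom. 34 (2025).

\bibitem[EK]{EK} E.~Elmanto, A.~Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem[Fal]{Fal} G.~Faltings, \emph{Toroidal resolutions for some matrix singularities}, in: Moduli of abelian varieties, Progr. Math. 195 (2001).

\bibitem[Fon]{Fon} J.-M.~Fontaine, \emph{Repr\'esentations $p$-adiques semi-stables}, Ast\'erisque 223 (1994).

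\bibitem[Gai]{Gai} D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

\bibitem[Gen]{Gen} A.~Genestier, \emph{Un mod\`ele semi-stable de la vari\'et\'e de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$}, Compos. Math. 123 (2000).

\bibitem[GL]{GL} I.~Gleason, J.~Louren\c co, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).

\bibitem[G\"or]{Goe} U.~G\"ortz, \emph{Computing the alternating trace of Frobenius on the sheaves of nearby cycles on local models for $\mathrm{GL}_4$ and $\mathrm{GL}_5$}, J. Algebra 278 (2004).

\bibitem[HN]{HN} T.~Haines, B.~C.~Ng\^o, \emph{Nearby cycles for local models of some Shimura varieties}, Compos. Math. 133 (2002).

\bibitem[HR]{HR} T.~Haines, T.~Richarz, \emph{The test function conjecture for parahoric local models}, J. Amer. Math. Soc. 34 (2021).

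\bibitem[HPR]{HPR} X.~He, G.~Pappas, M.~Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[KP]{KP} M.~Kisin, G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem[KPZ]{KPZ} M.~Kisin, G.~Pappas, R.~Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, arXiv preprint (2024).

\bibitem[LS]{LS} K.-W.~Lan, B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018).

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[Och]{Och} T.~Ochiai, \emph{$\ell$-independence of the trace of monodromy}, Math. Ann. 315 (1999).

\bibitem[PZ]{PZ} G.~Pappas, X.~Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).

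\bibitem[Ric]{Ric} T.~Richarz, \emph{Spaces with $\mathbf G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[RS]{RS} T.~Richarz, J.~Scholbach, \emph{Tate motives on Witt vector affine flag varieties}, Selecta Math. 27 (2021).

\bibitem[Sum]{Sum} H.~Sumihiro, \emph{Equivariant completion II}, J. Math. Kyoto Univ. 15 (1975).

\bibitem[Tsu]{Tsu} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\bibitem[YZZ]{YZZ} J.~Yang, I.~Zachos, Z.~Zhao, \emph{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
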